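\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,latexsym}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\e}{\varepsilon}
\newcommand{\al}{\alpha}
\newcommand{\del}{\partial}
\newcommand{\Cau}{\mathrm{Cau}}
\newcommand{\dist}{\mathrm{dist}}
\newcommand{\pf}{\noindent{\bf Proof:} }
\newcommand{\qed}{\hfill $\Box$\medskip}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{definition}{Definition}
\newtheorem{remark}{Remark}

\begin{document}

\title{Embedded constant mean curvature surfaces \\ with finite total curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction and statement of the result}

We construct complete, properly embedded surfaces in $\R^3$ which have nonzero
constant mean curvature (CMC) and finite total curvature,
$\int |K|\,dA<\infty$, and which are neither spheres nor cylinders. This
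answers a question of Schoen, recorded in \cite{GKS1}. He asked whether the
sphere and the cylinder are the only complete embedded, or Alexandrov
embedded, CMC surfaces with finite total curvature. The method is the one
introduced by Mazzeo and Pacard \cite{MP} to attach Delaunay ends to a minimal
surface. One solves the nonlinear equation separately on each building block,
with free boundary values, and then chooses those values so that the Cauchy
data of adjacent blocks agree.

The complete, noncompact, embedded CMC surfaces of revolution go back to
Delaunay \cite{D}. They are periodic and are classified by their necksize,
which is largest for the cylinder. By the work of Meeks \cite{Me} and of
Korevaar, Kusner and Solomon \cite{KKS}, a noncompact properly embedded CMC
surface of finite topology has at least two ends, is a Delaunay surface if it
has exactly two, and converges exponentially to a Delaunay surface along each
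end. Every period of a Delaunay surface other than the cylinder contributes
the same positive amount to $\int|K|$, and finite total curvature implies
finite topology \cite{Hu}. So the problem is to find a surface with at least
three ends, all of them asymptotic to cylinders.

Many CMC surfaces with three or more ends are known. Those of Kapouleas
\cite{K} and of Mazzeo and Pacard \cite{MP} have small necksizes, and the
necksizes of the symmetric examples of Gro\ss e-Brauckmann \cite{GB} stay away
from that of the cylinder. The connected sum theorem of Mazzeo, Pacard and
Pollack \cite{MPP} joins two tangent surfaces by a catenoidal neck, but it
perturbs their ends. Nor can one simply correct the ends afterwards. The
moduli space of surfaces with $k$ ends has formal dimension $3k-6$ modulo
congruence \cite{KMP}, and a cylindrical end imposes two conditions at the
extreme value of the necksize.

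The closest results are due to Gro\ss e-Brauckmann, Kusner and Sullivan. They
proved that a surface of genus zero with three ends has at most one
cylindrical end \cite{GKS2}, and that a coplanar surface of genus zero with at
least three ends cannot have all its ends cylindrical \cite{GKS3}. On the
other hand, they proposed in \cite{GKS1} a family of Alexandrov embedded
surfaces with only cylindrical ends, and supported it by computer experiments.
As far as we know, the existence of such a surface has not been proved. Some
embeddedness hypothesis is needed, because the bubbletons of Sterling and
Wente \cite{SW} are immersed annuli with cylindrical ends.

Our result is the following.

\begin{theorem}\label{th:main}
For every $g\ge1$ and every even $k\ge 4g+2$ there is a connected, complete,
properly embedded surface in $\R^3$ with nonzero constant mean curvature,
genus $g$ and $k$ ends, such that each end converges exponentially to a round
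cylinder. In particular, this surface has finite total curvature.
\end{theorem}

The simplest example is a torus with six ends. It is obtained from three
congruent cylinders, each touching the other two, by opening a small neck at
each point of contact.

The new ingredient is a cancellation. On the cylinder of radius one, with
axial coordinate $t$, the functions $\cos t$ and $\sin t$ are Jacobi fields,
and they deform the cylinder into Delaunay surfaces. A neck acts as a point
source which excites this oscillation all the way to infinity. However, necks
of relative sizes $c_j$ at the positions $t_j$ excite no oscillation at either
end, to first order, if
\[
\sum_j c_j\,e^{it_j}=0 .
\]
For instance, one may take two equal necks half a period apart. We find
arrangements of tangent cylinders in which this holds on every cylinder, and
we make the cancellation exact in the same fixed point argument which matches
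the Cauchy data. The condition plays the role of the balancing conditions of
Kapouleas \cite{K} and Traizet \cite{T}. The radius at which we cut the pieces
and the separate treatment of low and high Fourier modes are taken from
\cite{MP}, and the description of a neck by a Green function from \cite{MPP}.
All the estimates we need are proved below.

After fixing notation in \S 2, we construct the arrangements of cylinders in
\S 3. The linear and nonlinear problems on a cylinder with small holes are
solved in \S 4 and \S 5, and those on a catenoidal neck in \S 6 and \S 7. The
pieces are joined in \S 8, and in \S 9 we check that the result is embedded.

\section{Notation and conventions}

We take $H$ to be the sum of the principal curvatures, so that the cylinder of
radius one has $H=1$ for its inward normal. If a surface with unit normal
$\nu$ and second fundamental form $B$ has constant mean curvature, then a
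variation with velocity $Z$ changes $H$ at the rate
\begin{equation}\label{eq:var}
(\Delta+|B|^2)\langle Z,\nu\rangle .
\end{equation}
The graph of a function $z$, with its upward normal, has mean curvature
\begin{equation}\label{eq:graph}
M(z)=\mathrm{div}\,\frac{\nabla z}{\sqrt{1+|\nabla z|^2}}
=\sum M^{ij}(\nabla z)\,z_{ij},
\end{equation}
where the $M^{ij}$ are smooth even functions.

Fix $\al\in(0,1)$. The small parameter is $\e>0$, and we put
\[
\lambda=|\log\e|,\qquad \rho=\e^{3/4},\qquad \sigma=\lambda\rho^2 .
\]
Thus $\e^3=\rho^4$ and $\rho^2\ll\sigma\ll\e\ll\rho$. All assertions are made
for sufficiently small $\e$. Constants, including those implicit in
$O(\cdot)$, may depend on the configuration fixed in \S 3.4. They do not
depend on $\e$ or on the other parameters in their stated ranges.

In a Euclidean plane we write $y=r\omega$, with $\omega\in S^1$. If $z$ is
defined on one side of the circle $r=\rho$, its Cauchy data are
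\[
\Cau(z)=\big(z(\rho\omega),\ \rho\,\del_rz(\rho\omega)\big)
\in C^{2,\al}(S^1)\times C^{1,\al}(S^1),
\]
and errors in Cauchy data are measured in this space. A function on $S^1$ is
split as $\psi=\psi^0+\psi^1+\psi''$, according to the Fourier modes $j=0$,
$|j|=1$ and $|j|\ge2$. Let $D$ be the operator which multiplies the $j$th mode
by $|j|$. On functions of mean zero it is an isomorphism from $C^{2,\al}$ to
$C^{1,\al}$.

Finally, $|f|_{m,\varrho}$ is the $C^{m,\al}$ norm of $y\mapsto f(\varrho y)$
on $\{1\le|y|\le2\}$. If $\psi^0=0$, let $\psi^{\rm out}$ be the bounded
harmonic function on $\{r\ge\rho\}$ equal to $\psi(\omega)$ at $\rho\omega$.
Then
\begin{equation}\label{eq:out}
\Cau(\psi^{\rm out})=(\psi,-D\psi),\qquad
|\psi^{\rm out}|_{2,\varrho}\le C\,\frac{\rho}{\varrho}\,\|\psi\|_{C^{2,\al}}
\quad(\varrho\ge\rho).
\end{equation}

\section{Configurations of cylinders}

\subsection{Balanced and regular configurations}

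Let $(V,E)$ be a finite connected graph with $E\neq\emptyset$ and without
loops or multiple edges. A {\it configuration} consists of oriented lines
$\ell_v\subset\R^3$, $v\in V$, no two of them parallel, and weights $c_e>0$,
$e\in E$. We write $C_v$ for the cylinder of radius one about $\ell_v$.

For $e=\{v,v'\}$, let $t_{ve}$ be the arclength coordinate on $\ell_v$ of the
point nearest to $\ell_{v'}$. The origin on $\ell_v$ is chosen so that
$\sum_{e\ni v}t_{ve}=0$. Set
\[
h_e=\dist(\ell_v,\ell_{v'})-2,\qquad
F_v=\sum_{e\ni v}c_e\exp(it_{ve}),\qquad
\Phi=(h,F)\in\R^E\times\C^V .
\]

We allow a finite symmetry group $G$, possibly trivial, acting on the graph
and by isometries on $\R^3$. A configuration is invariant if these actions
permute the unoriented lines compatibly and preserve the weights. The
invariant configurations near a given one form a manifold, since they are the
fixed points of a smooth action of $G$. The group also acts on
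$\R^E\times\C^V$: it permutes the entries, and conjugates $F_v$ whenever it
reverses the orientation of $\ell_v$. If ${\cal Y}$ denotes the fixed subspace
of this action, then $\Phi$ maps invariant configurations into ${\cal Y}$.

\begin{definition}
An invariant configuration is {\rm balanced} if $\Phi=0$ and
$\dist(\ell_v,\ell_{v'})>2$ for all distinct nonadjacent $v,v'$. It is
{\rm regular} if $\Phi$, as a map from invariant configurations to ${\cal Y}$,
is a submersion there.
\end{definition}

In a balanced configuration the solid cylinders have disjoint interiors, and
there is one point of contact for each edge. No point lies on three cylinders,
since two of them would be on the same side of the common tangent plane and
would overlap.

\begin{theorem}\label{th:glue}
Given a regular balanced configuration, there is for each small $\e>0$ a
connected, complete, properly embedded surface $M_\e$ with $H=1$, genus
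$|E|-|V|+1$ and $2|V|$ ends. Each end is the normal graph, over half of a
cylinder of radius one, of a function which decays exponentially in
$C^{2,\al}$. As $\e\to0$, the surfaces $M_\e$ converge to $\bigcup C_v$ on
compact sets which avoid the points of contact.
\end{theorem}

This is proved in \S\S 4--9. Theorem~\ref{th:main} follows from it and the
next two propositions.

\subsection{Rings}

\begin{proposition}\label{pr:ring}
For every $m\ge3$ there is a regular balanced configuration whose graph is a
cycle of length $m$, with $G$ dihedral of order $2m$.
\end{proposition}

\pf For $a>0$ and $0<\beta<\pi/2$, let
$\ell_0=\{(a,t\cos\beta,t\sin\beta):t\in\R\}$, and let $\ell_j$ be its image
under the rotation by $2\pi j/m$ about the third axis. No two of these lines
are parallel. Let $G$ be generated by these rotations and the half-turn about
the first axis. The nearby invariant configurations are parametrized by $a$,
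$\beta$ and the common weight $c$.

Put $\gamma=\pi j/m$, where $1\le j\le m-1$. After a rotation, $\ell_j$ and
$\ell_0$ become the lines
\[
a(\cos\gamma,\pm\sin\gamma,0)
+t\,(\mp\sin\gamma\cos\beta,\ \cos\gamma\cos\beta,\ \sin\beta).
\]
Their common perpendicular has direction $(0,\sin\beta,-\cos\gamma\cos\beta)$.
Its length $d$ and the coordinates $t=\mp t_*$ of its feet are given by
\[
d=\frac{2a\sin\beta\sin\gamma}{w},\qquad
t_*=\frac{a\cos\beta\sin\gamma\cos\gamma}{w^2},\qquad
w=\sqrt{1-\cos^2\beta\sin^2\gamma}.
\]
Since $d$ increases strictly with $\sin\gamma$, nonconsecutive lines are
further apart than consecutive ones.

Now take $j=1$. The two feet on each line are at $\pm t_*$, so
${\cal Y}\cong\R^2$ and $\Phi=(d-2,\,2c\cos t_*)$. The ratio
$2t_*/d=\cos\gamma\cot\beta/w$ has negative derivative in $\beta$, and it
decreases from $\infty$ to $0$. Both $d$ and $t_*$ are proportional to $a$.
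Hence $(a,\beta)\mapsto(d,t_*)$ is a diffeomorphism onto $(0,\infty)^2$. The
configuration with $d=2$, $t_*=\pi/2$ and $c=1$ is balanced and regular. \qed

\subsection{Configurations of higher genus}

\begin{proposition}\label{pr:petal}
For $g\ge2$ and $m\ge2g+1$ there is a regular balanced configuration with
$|V|=m$, $|E|-|V|+1=g$ and $G$ trivial.
\end{proposition}

\pf We begin with intersecting lines, and then perturb and dilate them. Mark
$2g$ distinct points on a line $\ell_0$. Join them in pairs by $g$ polygonal
paths, each having at least two segments, with $m-1$ segments in all. Take the
lines containing these segments, together with $\ell_0$. If the interior
corners of the paths are in general position, no two lines are parallel, and
two lines meet only at a corner or a marked point. Call two lines adjacent if
they meet. The graph then consists of $g$ cycles through the vertex $0$. This
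vertex has degree $2g$, and all others have degree two.

For nearby lines let $d_e$ be the signed distance between the two lines of
$e$, and consider
\[
\Psi=\big((d_e),(t_{ve})\big)\in\R^E\times{\cal T},\qquad
{\cal T}=\Big\{(t_{ve}):\ \sum_{e\ni v}t_{ve}=0\ \mbox{ for all }v\Big\}.
\]
We claim that $\Psi$ is a submersion. Each edge $e$ contains a vertex of
degree two. Rotate the corresponding line about its other point of
intersection, out of the plane spanned by the two lines of $e$. This changes
$d_e$ to first order and keeps all the other $d_{e'}$ equal to zero. Next,
moving the marked points along $\ell_0$ and the corners in space keeps all the
$d_e$ equal to zero. The $t_{ve}$ record the relative positions of the marked
points and the lengths of the segments. With the marked points fixed, these
lengths have independent differentials. Indeed, a linear relation among them
gives at each corner a relation between two nonparallel vectors, and every
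segment has a corner as an endpoint. This proves the claim.

Let $(0,t^0)$ be the initial value of $\Psi$. For large $R$, choose
$t^R\in{\cal T}$ at bounded distance from $Rt^0$ so that, for each $v$, the
points $\exp(it^R_{ve})$ are equally spaced on the unit circle. By the claim
there are lines, tending to the initial ones as $R\to\infty$, for which
$\Psi=R^{-1}((2,\dots,2),t^R)$. Dilate them by $R$ and take all $c_e=1$. Then
$\Phi=0$, nonadjacent lines are at distance of order $R$, and $\Psi$ is still
a submersion.

For regularity it remains to see that $F$ is a submersion as a function of
$(t,c)\in{\cal T}\times\R^E$. Suppose that
$\sum_v\mathrm{Re}(\bar\mu_v\,dF_v)=0$, and set
$\mu_{ve}=\bar\mu_v\exp(it_{ve})$. Varying $t$ shows that
$\mathrm{Im}\,\mu_{ve}$ does not depend on $e$. Since
$\sum_{e\ni v}\mu_{ve}=\bar\mu_vF_v=0$, every $\mu_{ve}$ is real. At the
vertex $0$ there are $2g\ge4$ equally spaced phases, so $\mu_0=0$. Varying
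$c_e$ gives $\mu_{ve}+\mu_{v'e}=0$ for $e=\{v,v'\}$. The graph is connected,
so all the $\mu_v$ vanish. \qed

\subsection{Coordinates near the points of contact}

From now on we fix a regular balanced configuration. By regularity, it belongs
to a smooth family of invariant configurations, indexed by small
$Y=(h,F)\in{\cal Y}$, along which $\Phi=Y$. We always assume that
$|Y|\le1/\lambda$, and usually omit $Y$ from the notation.

For $e=\{v,v'\}$ let $o_e$ be the midpoint of the common perpendicular of
$\ell_v$ and $\ell_{v'}$. Let $n_{ve}=-n_{v'e}$ be the unit vector from $o_e$
towards $\ell_v$, and let $\Pi_e=n_{ve}^\perp$. We identify $\Pi_e$ with its
position at $Y=0$ by the smallest rotation matching the vectors $n_{ve}$. Near
$o_e$, the cylinder $C_v$ consists of the points $o_e+x+z\,n_{ve}$, with
$x\in\Pi_e$ and
\[
z=\tfrac12h_e+q_{ve}(x),\qquad q_{ve}(x)=1-\sqrt{1-x_2^2}.
\]
Here $(x_1,x_2)$ are orthonormal coordinates with $x_1$ along $\ell_v$. Let
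$A_{ve}$ be the Hessian of $q_{ve}$ at $x=0$ and $Y=0$. Because the two lines
are not parallel,
\begin{equation}\label{eq:hess}
A_{ve}+A_{v'e}\quad\mbox{is positive definite.}
\end{equation}
Fix $\delta\in(0,1/8)$ and $T>0$ so that on each cylinder the patches
$\{|x|\le4\delta\}$ are disjoint and lie in $\{|t|<T-1\}$.

The neck corresponding to $e$ will be centered over a point $\xi_e\in\Pi_e$
with $|\xi_e|\le\lambda\rho$. We use the coordinate $y=x-\xi_e=r\omega$ on
both cylinders and on the neck.

\section{The Jacobi operator on a punctured cylinder}

In this section and the next we fix $v$ and drop it from the subscripts. In
the flat coordinates $(t,\theta)$ on $C_v$, the Jacobi operator is
\[
L=\del_t^2+\del_\theta^2+1 .
\]
For each $e\ni v$ let $p_e\in C_v$ be the point of the patch with $y=0$, and
let $C^*$ be the complement of these points. Let $C_\varrho$ be the cylinder
with the discs $\{r<\varrho\}$ removed. For functions on $C^*$ set
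\[
\|f\|_{m,\mu}=\sum_{e\ni v}\ \sup_{0<\varrho\le\delta}
\varrho^{-\mu}|f|_{m,\varrho}+\|f\cosh t\|_{C^{m,\al}(C_\delta)},
\]
and call the resulting space $C^{m,\al}_\mu$. On $C_\rho$ we use the same
norm, with $\varrho\ge\rho$.

We fix three smooth cutoff functions, the same for all $v$ and $e$. First,
$\chi_e=\chi(r)$ equals $1$ for $r\le\delta$ and vanishes for $r\ge2\delta$.
Second, $\eta_\pm=\eta(\pm t)$, where $\eta=0$ for $t\le T$ and $\eta=1$ for
$t\ge T+1$. Third, $\zeta(t)\ge0$ is even, not identically zero, and supported
in $T\le|t|\le T+1$. Put
\[
J=\mathrm{span}\{\cos\theta,\sin\theta,t\cos\theta,t\sin\theta\},\qquad
{\cal Z}=\mathrm{span}\{\zeta\cos t,\zeta\sin t\},
\]
\[
{\cal E}=C^{2,\al}_{-1/2}\oplus\eta_+J\oplus\eta_-J,\qquad
{\cal F}=C^{0,\al}_{-5/2}.
\]
The Jacobi fields in $J$ come from rigid motions. We do not allow the fields
$\cos t$ and $\sin t$ on the ends, and so we can invert $L$ only modulo
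${\cal Z}$.

An element $f\in{\cal Z}$ is determined by its {\it moment}
$\int f\exp(it)\,dt\,d\theta$, which can be any complex number. If $f$ is a
distribution on $C_v$ which is an integrable function outside a compact set,
let $Pf\in{\cal Z}$ be the element with the same moment as $f$. We regard
$f\in{\cal F}$ as the distribution
\[
\phi\longmapsto\int f\,\Big(\phi-\sum_e\phi(p_e)\chi_e\Big),
\]
which makes sense because $r^{-3/2}$ is locally integrable.

\begin{proposition}\label{pr:lin}
There is a uniformly bounded linear map ${\cal G}:{\cal F}\to{\cal E}$ with
$L{\cal G}f=f-Pf$ on $C^*$. There are also functions $\Gamma_e$, uniformly
bounded in ${\cal E}$ and smooth away from $p_e$, such that
$L\Gamma_e=-2\pi P\delta_{p_e}$ on $C^*$. Near $p_e$ they satisfy
\begin{equation}\label{eq:green}
|\Gamma_e-\log\dist(\cdot,p_e)-\gamma_e|_{2,\varrho}\le C\varrho
\end{equation}
for some bounded constants $\gamma_e$.
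\end{proposition}

\pf Separation of variables gives the fundamental solution
\[
\Gamma(t,\theta)=\frac1{2\pi}\Big(\frac12\sin|t|+|t|\cos\theta
-\sum_{j\ge2}\frac{\exp(-\sqrt{j^2-1}\,|t|)}{\sqrt{j^2-1}}\cos j\theta\Big).
\]
It is locally in $L^2$ and $\Delta\Gamma=\delta_0-\Gamma$. Hence
$\Gamma-\frac1{2\pi}\log\dist(\cdot,0)$ is in $W^{2,p}$ near $0$ for all
finite $p$, and so is $C^1$. Define
\[
{\cal G}f=\Gamma*(f-Pf),\qquad
\Gamma_e=2\pi\,\Gamma*(\delta_{p_e}-P\delta_{p_e}).
\]

Suppose that $\|f\|_{0,-5/2}\le1$. At a point $p$ at distance
$\varrho\le3\delta$ from $p_e$, the contribution of $\chi_ef$ to ${\cal G}f$ is
\[
\int\chi_ef(p')\,\big(\Gamma(p-p')-\Gamma(p-p_e)\big)\,dp' .
\]
In flat coordinates centered at $p_e$, this is bounded by
\[
C+C\int_{\R^2}|p'|^{-5/2}\,\Big|\log\frac{|p-p'|}{\varrho}\Big|\,dp'
\le C\varrho^{-1/2},
\]
since the last integral converges and is homogeneous of degree $-1/2$ in $p$.
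All other contributions are bounded on $\{|t|\le T+2\}$.

Now let $t>T$, and let $f_j(t)$ be the Fourier coefficients of $f-Pf$. The
moment of $f-Pf$ is zero, so the zeroth mode of ${\cal G}f$ equals
$\int_t^\infty\sin(t'-t)f_0(t')\,dt'$. The modes $j=\pm1$ are affine functions
with bounded coefficients, plus $\int_t^\infty(t'-t)f_j(t')\,dt'$. These
integrals are $O(\exp(-t))$. The rest of the kernel is locally integrable and
is $O(\exp(-\sqrt3|t|))$ for $|t|\ge1$, so it also contributes $O(\exp(-t))$.
The end $t<-T$ is treated in the same way, and so are the ends for $\Gamma_e$.
Rescaled Schauder estimates turn these pointwise bounds into the bounds in
${\cal E}$. Applied to the $C^1$ remainder of $\Gamma$, they also give
(\ref{eq:green}). \qed

\section{CMC surfaces near a cylinder with holes}

Let $\nu$ be the inward normal of $C_v$. We use a smooth vector field
$\tilde\nu$ with $\langle\tilde\nu,\nu\rangle=1$. It equals
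$n_e/\langle n_e,\nu\rangle$ on $\{|x|\le3\delta\}$, equals $\nu$ outside the
patches, and is interpolated by a fixed cutoff function of $|x|$. Each element
of $J$ is the normal component of a unique Killing field in the span of the
translations perpendicular to $\ell_v$ and the rotations about lines meeting
$\ell_v$ perpendicularly.

Let $w=w_0+\eta_+j_++\eta_-j_-$ be a function on $C_\rho$, where $w_0$ decays
and $j_\pm\in J$ correspond to the Killing fields $\kappa_\pm$. We associate
to $w$ the surface
\begin{equation}\label{eq:surf}
C_\rho\ni p\longmapsto
\exp\big(\eta_+(p)\kappa_++\eta_-(p)\kappa_-\big)\,
\big(p+w_0(p)\tilde\nu(p)\big).
\end{equation}
Its ends are normal graphs of $w_0$ over rigidly displaced halves of $C_v$.
Over $\{\rho\le r\le2\delta\}$ it is the graph of
\begin{equation}\label{eq:z}
z_e=\tfrac12h_e+q_e+\tilde w,\qquad\tilde w=w\sqrt{1+|\nabla q_e|^2}.
\end{equation}
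By (\ref{eq:var}) its mean curvature is $H=1+Lw+Q(w)$, where $Q$ vanishes to
second order at $w=0$.

\begin{proposition}\label{pr:ext}
For each $e\ni v$, let $|b_e|\le\sigma$, and let $\psi_e$ have mean zero and
$\|\psi_e\|_{C^{2,\al}}\le\sigma$. Put $a_e=\e c_e+b_e$. Then there is a
surface $S_v$ of the form (\ref{eq:surf}) with the following properties.

\noindent{\rm (i)} The function $H-1$ belongs to ${\cal Z}$, and
\[
m_v:=-\frac1{2\pi\e}\int(H-1)\exp(it)\,dt\,d\theta=F_v+O(\lambda\e^{1/2}).
\]
{\rm (ii)} There are constants $k_e=O(\lambda\e)$ such that
\[
\Cau(z_e)=\big(\tfrac12h_e+k_e+\rho A_e\xi_e\cdot\omega+\psi_e,\ \
a_e+\rho A_e\xi_e\cdot\omega-D\psi_e\big)+O(\rho^2).
\]
{\rm (iii)} On $C_\delta$ the function $w$ is $O(\e)$ in the norm of
${\cal E}$. For $\rho\le r\le\delta$ we have $\tilde w=a_e\log r+O(\e)$ and
$|\nabla\tilde w|\le C\e/r$.

\noindent{\rm (iv)} For fixed $\e$, both $m_v$ and $\Cau(z_e)$ depend
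continuously on $(Y,\xi,b,\psi)$, when functions on $S^1$ are given the
topology of uniform convergence.
\end{proposition}

\pf We look for $w=W+u$, where
\[
W=\sum_{e\ni v}\big(a_e\Gamma_e+\chi_e\psi_e^{\rm out}\big),\qquad
\|u\|_{\cal E}\le\lambda\rho^{5/2}.
\]
Let ${\cal X}$ extend functions from $C_\rho$ to $C^*$, by continuing the
boundary values as constants along rays and cutting off to zero at $r=\rho/2$
with a fixed function of $r/\rho$. This operator is uniformly bounded in the
norm $\|\cdot\|_{0,-5/2}$. We shall solve
\begin{equation}\label{eq:fix}
u={\cal G}{\cal X}f(u),\qquad
f(u)=-Q(W+u)-\sum_eL(\chi_e\psi_e^{\rm out}).
\end{equation}

{\bf Step 1:} We estimate $f(u)$. In a patch,
$L=\Delta_x-x_2^2\del_2^2-x_2\del_2+1$, and $|x|\le2\lambda r$ when
$r\ge\rho$. By (\ref{eq:out}),
\[
|L(\chi_e\psi_e^{\rm out})|_{0,\varrho}\le C\lambda^2\sigma\rho/\varrho ,
\qquad\mbox{so}\qquad
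\|L(\chi_e\psi_e^{\rm out})\|_{0,-5/2}\le C\lambda^3\rho^3 .
\]
For $\rho\le\varrho\le\delta$, the bound on $u$, together with (\ref{eq:out})
and (\ref{eq:green}), gives $|\nabla\tilde w|_{1,\varrho}\le C\e/\varrho$.
Also $|\nabla q_e|_{0,\varrho}\le C\lambda\varrho$. Writing $q=q_e$, we have
from (\ref{eq:graph})
\begin{align*}
Q(w)={}&\sum\big[M^{ij}(\nabla q+\nabla\tilde w)-M^{ij}(\nabla q)\big]
\tilde w_{ij}\\
&+\sum\big[M^{ij}(\nabla q+\nabla\tilde w)-M^{ij}(\nabla q)
-dM^{ij}(\nabla q)\nabla\tilde w\big]q_{ij}.
\end{align*}
Since $dM^{ij}(0)=0$, Taylor's formula yields
\[
|Q(w)|_{0,\varrho}\le C\Big(\lambda\varrho+\frac\e\varrho\Big)
\frac{\e^2}{\varrho^3}+C\frac{\e^2}{\varrho^2}
\le C\Big(\frac{\lambda\e^2}{\varrho^2}+\frac{\e^3}{\varrho^4}\Big),
\]
and, for $u$ and $u'$ in the ball,
\[
|Q(W+u)-Q(W+u')|_{0,\varrho}\le
C\Big(\lambda\e+\frac{\e^2}{\varrho^2}\Big)\varrho^{-2}|u-u'|_{2,\varrho}.
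\]
On $C_\delta$ the mean curvature is a smooth function of $w$ in the
exponentially weighted norms, because for $|t|\ge T+1$ it depends only on
$w_0$. There $w=O(\e)$, so $Q$ has size $O(\e^2)$ and Lipschitz constant
$O(\e)$. Since $\e^2=\rho^{8/3}$ and $\e^3=\rho^4$, we conclude that
\[
\|f(u)\|_{0,-5/2}\le C\big(\lambda^3\rho^3+\lambda\e^2+\e^3\rho^{-3/2}\big)
\le C\rho^{5/2},
\]
\[
\|f(u)-f(u')\|_{0,-5/2}\le C\e^{1/2}\|u-u'\|_{\cal E}.
\]
The contraction principle gives a unique solution of (\ref{eq:fix}) in the
ball, and this solution satisfies $\|u\|_{\cal E}\le C\rho^{5/2}$.

{\bf Step 2:} We verify (i)--(iii). On $C_\rho$, Proposition~\ref{pr:lin} and
(\ref{eq:fix}) give
\[
H-1=-2\pi\sum_ea_eP\delta_{p_e}-P{\cal X}f(u)\in{\cal Z}.
\]
The $t$ coordinate of $p_e$ is $t_{ve}+O(\lambda\rho)$. Hence
$m_v=F_v+O(\lambda\rho+\sigma/\e+\rho^{5/2}/\e)$, which is (i).

For (ii) we measure errors in the norm $|\cdot|_{2,\rho}$. On
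$\{\rho\le r\le2\rho\}$, both $\dist(\cdot,p_e)/r$ and
$\sqrt{1+|\nabla q_e|^2}$ are $1+O(\lambda^2\rho^2)$, and $u=O(\rho^2)$. By
(\ref{eq:green}), and because $\e\rho\ll\rho^2$,
\[
\tilde w=a_e\log r+\mbox{const}+\psi_e^{\rm out}+O(\rho^2),
\]
with a constant of size $O(\e)$. Moreover,
\[
q_e(\xi_e+y)=q_e(\xi_e)+\nabla q_e(\xi_e)\cdot y+O(\rho^2).
\]
Here $q_e(\xi_e)=O(\lambda^2\rho^2)$, and
$\nabla q_e(\xi_e)=A_e\xi_e+O(\rho)$ since $|Y||\xi_e|\le\rho$. This proves
(ii). Assertion (iii) follows from the form of $W$ and the bound on $u$, since
$|x|^2|\log r|$ is bounded for $\rho\le r\le\delta$.

{\bf Step 3:} For (iv), take a convergent sequence of parameters, and identify
the cylinders by rigid motions depending continuously on $Y$. The $\psi_e$ are
bounded in $C^{2,\al}$, so they converge in $C^2$. Every subsequence of the
solutions $u$ has a further subsequence which converges in $C^2$ on compact
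subsets of the limiting punctured cylinder, and whose components in $J$
converge. The functions ${\cal X}f(u)$ vanish for $r\le\rho/2$ and have a
common exponential bound. So dominated convergence allows us to pass to the
limit in (\ref{eq:fix}). The limit lies in the ball where the solution is
unique. Hence the whole sequence converges, and (iv) follows. \qed

\section{The Jacobi operator on the catenoid}

Let $\Sigma$ be the catenoid $(s,\omega)\mapsto(\omega\cosh s,\,s)$, where
$\omega=(\cos\theta,\sin\theta)$, with the normal
$\nu=(-\omega,\sinh s)/\cosh s$. Its Jacobi operator is
\[
L_\Sigma=\frac1{\cosh^2s}\Big(\del_s^2+\del_\theta^2+\frac2{\cosh^2s}\Big).
\]
Write $|u|_{m,[s]}$ for the $C^{m,\al}$ norm in the variables $(s,\theta)$ on
$[s,s+1]\times S^1$. Let $C^{m,\al}_\mu(\Sigma)$ be the space with the norm
$\|u\|_{m,\mu}=\sup_s(\cosh s)^{-\mu}|u|_{m,[s]}$. The following fact is
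standard, cf.\ \cite{MP}, and we include its short proof.

\begin{proposition}\label{pr:cat}
The operator $L_\Sigma:C^{2,\al}_{3/2}(\Sigma)\to C^{0,\al}_{-1/2}(\Sigma)$
has a bounded right inverse ${\cal G}_\Sigma$ which commutes with the
symmetries of $\Sigma$.
\end{proposition}

\pf Put $U=(\cosh s)^{3/2}$. After normalizing, we must solve
\[
u_j''+(2\cosh^{-2}s-j^2)\,u_j=f_j,\qquad|f_j|\le U .
\]
If $|j|\ge2$, the maximum principle applies, and
\[
U''+(2\cosh^{-2}s-j^2)U=\big(\tfrac94-j^2+\tfrac54\cosh^{-2}s\big)U
\le-\big(j^2-\tfrac72\big)U .
\]
Solving Dirichlet problems on $[-n,n]$ and letting $n\to\infty$, we find a
solution with $|u_j|\le U/(j^2-7/2)$. It is the only solution which is $O(U)$,
because a nonzero homogeneous solution grows like $\exp|js|$ in at least one
direction. These bounds are summable in $j$.

If $|j|\le1$, take the solution with $u_j(0)=u_j'(0)=0$. The homogeneous
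solutions are $\tanh s$ and $s\tanh s-1$ for $j=0$, and $1/\cosh s$ and
$\sinh s+s/\cosh s$ for $|j|=1$. Variation of constants gives $|u_j|\le CU$.
Schauder estimates complete the proof. \qed

\section{CMC surfaces near a truncated catenoid}

\begin{proposition}\label{pr:neck}
Let $a/\e$ lie in a fixed compact subset of $(0,\infty)$. Let $\tau\in\R^2$
satisfy $|\tau|\le\lambda\rho$, and let $\varphi_\pm=\varphi_\pm''$ satisfy
$\|\varphi_\pm\|_{C^{2,\al}}\le\sigma$. Then there is a compact embedded
annulus with $H=1$ in $\{r\le\rho,\ |z|\le C\lambda\e\}$, which meets
$\{r=\rho\}$ only along its boundary. Near its two boundary curves it is given
by $\pm z=z_\pm(y)$, where $M(z_\pm)=1$ and
\[
\Cau(z_\pm)=\Big(a\log\frac{2\rho}a\pm\rho\tau\cdot\omega+\varphi_\pm,\ \
a\pm\rho\tau\cdot\omega+D\varphi_\pm\Big)+O(\rho^2).
\]
These Cauchy data depend continuously on $(a,\tau,\varphi_\pm)$, in the sense
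of Proposition~\ref{pr:ext}(iv).
\end{proposition}

\pf Dilate by $1/a$, and put $R=\rho/a=\cosh s_R$ with $s_R>0$. Then $R$ is
comparable to $\e^{-1/4}$, and we need mean curvature $a$ over
$\{|s|\le s_R\}\subset\Sigma$. Fix a smooth vector field $\tilde\nu$ on
$\Sigma$ which is invariant under its symmetries, satisfies
$\langle\tilde\nu,\nu\rangle=1$, and is vertical for $|s|\ge2$. The surface
$p+w(p)\tilde\nu(p)$ has mean curvature $L_\Sigma w+Q(w)$. After division by
$\cosh s$, the piece $[s,s+1]\times S^1$ of $\Sigma$ has uniformly bounded
geometry. Therefore
\begin{equation}\label{eq:Qcat}
|Q(w)-Q(w')|_{0,[s]}\le\frac C{\cosh^3s}
\big(|w|_{2,[s]}+|w'|_{2,[s]}\big)\,|w-w'|_{2,[s]},
\end{equation}
as long as $|w|_{2,[s]}$ and $|w'|_{2,[s]}$ are small compared with $\cosh s$.

Let $\varphi_\pm^{\rm in}$ be the bounded solution of
$(\del_s^2+\del_\theta^2)\varphi^{\rm in}_\pm=0$ on $\{\pm s\le s_R\}$ with
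boundary value $\varphi_\pm$. Let $\eta_0(s)$ be a cutoff function equal to
$0$ for $s\le1$ and to $1$ for $s\ge2$, and set
\[
W=\Big(\sinh s+\frac s{\cosh s}\Big)\tau\cdot\omega
+\frac1a\sum_\pm\eta_0(\pm s)\,\varphi_\pm^{\rm in}.
\]
The first term is a Jacobi field. The second contains only modes $|j|\ge2$, so
its norm $|\cdot|_{2,[s]}$ is at most
$C(\sigma/a)R^{-2}\cosh^2s=C\lambda a\cosh^2s$. Consequently, on
$\{|s|\le s_R\}$,
\[
|W|_{2,[s]}\le C\lambda\rho\cosh s,\qquad
\|L_\Sigma W\|_{0,-1/2}\le C\lambda a .
\]

Let ${\cal X}$ now extend functions beyond $|s|=s_R$, by continuing the
boundary values independently of $s$ and cutting off over a unit interval. We
solve
\[
u={\cal G}_\Sigma{\cal X}\big(a-L_\Sigma W-Q(W+u)\big)
\]
in the ball $\|u\|_{2,3/2}\le\lambda aR^{1/2}$. In this ball
$|u|_{2,[s]}\le C\lambda\rho\cosh s$ for $|s|\le s_R$. By (\ref{eq:Qcat}), the
right side has Lipschitz constant $O(\lambda\rho)$ and norm at most
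\[
C\big(aR^{1/2}+\lambda a+\lambda^2\rho^2\big)\le CaR^{1/2}.
\]
So there is a unique fixed point. It satisfies
$a|u|_{2,[s]}\le Ca^2R^2=C\rho^2$ for $|s|\le s_R$.

The function $w=W+u$ is $O(\lambda\rho R)=o(1)$ in $C^1$. The surface is
therefore $C^1$ close to $\Sigma$ on $\{|s|\le3\}$, and on $\{|s|\ge2\}$ it
consists of two disjoint vertical graphs. Hence it is embedded. In the
original scale these graphs are
\[
z_\pm=a|s|+aw\coth|s|,\qquad r=a\cosh s,\qquad
r\del_r=\coth|s|\ \del_{|s|}.
\]
Now $s_R=\log 2R+O(R^{-2})$ and $\coth s_R=1+O(R^{-2})$, while $aR^{-2}$ and
$\sigma s_RR^{-2}$ are both $O(\rho^2)$. This gives the formula for the Cauchy
data. Continuity follows from compactness and uniqueness, as in Step 3 of the
proof of Proposition~\ref{pr:ext}. \qed

\section{Matching the Cauchy data}

We now assemble the pieces. The full set of parameters is
\[
{\cal P}=\big(Y,\ \xi_e,\ \beta_{ve},\ \tau_{ve},\ b_{ve},\ \varphi_{ve},\
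\psi_{ve}\big).
\]
For $e=\{v,v'\}$ we require $\beta_{v'e}=-\beta_{ve}\in\R$ and
$\tau_{v'e}=-\tau_{ve}\in\Pi_e$. The functions $\varphi_{ve}$ and $\psi_{ve}$
are defined on the unit circle of $\Pi_e$, with $\varphi_{ve}=\varphi_{ve}''$
and $\psi_{ve}^0=0$. The group $G$ acts linearly on these parameters. Let
${\cal B}$ be the set of invariant ${\cal P}$ such that
\[
|Y|\le1/\lambda,\quad|\beta_{ve}|\le1,\quad
|\xi_e|,|\tau_{ve}|\le\lambda\rho,\quad
|b_{ve}|,\|\varphi_{ve}\|_{C^{2,\al}},\|\psi_{ve}\|_{C^{2,\al}}\le\sigma .
\]
This set is convex, and it is compact for uniform convergence.

For ${\cal P}\in{\cal B}$, Proposition~\ref{pr:ext} gives a surface $S_v$ for
each vertex, with graph functions $z_{ve}$. For each edge $e=\{v,v'\}$, apply
Proposition~\ref{pr:neck} with
\[
a=\e c_e,\qquad\tau=\tau_{ve},\qquad\varphi_+=\varphi_{ve},\qquad
\varphi_-=\varphi_{v'e}.
\]
Place this annulus with its origin at $o_e+\xi_e+\beta_{ve}n_{ve}$ and its
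vertical direction along $n_{ve}$, and call it $N_e$. It does not depend on
the ordering of $v$ and $v'$.

Subtract from $\Cau(z_{ve})$ the Cauchy data of the corresponding sheet of
$N_e$. Let ${\cal M}({\cal P})$ be the collection of all these differences,
together with the numbers $m_v$. The map ${\cal M}$ is continuous. Its values
are $G$-invariant, because the cutoff functions, extension operators and right
inverses used above commute with isometries, and the fixed points are unique.

\begin{proposition}\label{pr:match}
There is a point ${\cal P}\in{\cal B}$ with ${\cal M}({\cal P})=0$. At this
point $h_e$ and $\beta_{ve}$ are $O(\lambda\e)$.
\end{proposition}

\pf By Propositions~\ref{pr:ext} and~\ref{pr:neck},
${\cal M}={\cal L}+{\cal R}$, where ${\cal L}$ is the linear map whose
components are the $F_v$ and the pairs
\begin{align*}
f_{ve}&=\tfrac12h_e-\beta_{ve}+\rho(A_{ve}\xi_e-\tau_{ve})\cdot\omega
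+\psi_{ve}-\varphi_{ve},\\
g_{ve}&=b_{ve}+\rho(A_{ve}\xi_e-\tau_{ve})\cdot\omega
-D(\psi_{ve}+\varphi_{ve}).
\end{align*}
The remainder ${\cal R}$ is $O(\lambda\e^{1/2})$ in the components $F_v$. It
is $O(\lambda\e)$ in the constant modes $f^0_{ve}$, and $O(\rho^2)$ in all
other components.

The map ${\cal L}$ is equivariant, and we can invert it mode by mode. The
constant modes give
\[
h_e=f^0_{ve}+f^0_{v'e},\qquad2\beta_{ve}=f^0_{v'e}-f^0_{ve},\qquad
b_{ve}=g^0_{ve}.
\]
The modes $|j|=1$ give
\[
2\psi^1_{ve}=f^1_{ve}-g^1_{ve},\qquad
2\rho(A_{ve}\xi_e-\tau_{ve})\cdot\omega=f^1_{ve}+g^1_{ve}.
\]
Adding the last equations for $v$ and $v'$ eliminates $\tau$, and then
(\ref{eq:hess}) determines $\rho\xi_e$, and hence $\rho\tau_{ve}$. The higher
modes give
\[
\psi''_{ve}-\varphi_{ve}=f''_{ve},\qquad
\psi''_{ve}+\varphi_{ve}=-D^{-1}g''_{ve}.
\]
Notice that the $f^0_{ve}$ affect only $h$ and $\beta$. So the components of
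$-{\cal L}^{-1}{\cal R}({\cal P})$ satisfy
\[
F=O(\lambda\e^{1/2}),\qquad h,\beta=O(\lambda\e),\qquad\xi,\tau=O(\rho),
\qquad b,\varphi,\psi=O(\rho^2).
\]
Since $\lambda\to\infty$, the map $-{\cal L}^{-1}{\cal R}$ sends ${\cal B}$
into itself when $\e$ is small. It is continuous, because the Fourier
coefficients of its values depend continuously on ${\cal P}$ and these values
lie in the compact set ${\cal B}$. By Schauder's theorem it has a fixed point,
which is a zero of ${\cal M}$. \qed

Fix these parameters and put $M_\e=\bigcup S_v\cup\bigcup N_e$. On $S_v$ the
function $H-1$ lies in ${\cal Z}$ and has zero moment, so it vanishes. Near
each circle where two pieces meet, $M_\e$ is the graph of a $C^1$ function
which is $C^{2,\al}$ and solves $M(z)=1$ on either side. This function is a
$C^{1,1}$ weak solution across the circle, and so is smooth. Thus $M_\e$ is a
smooth immersed surface without boundary, with $H=1$.

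\section{The embeddedness of the solutions}

Each $N_e$ is embedded by Proposition~\ref{pr:neck}. Each $S_v$ is properly
embedded. Indeed, the graph of $w_0$ is $C^1$ close to $C_\rho$ by
Proposition~\ref{pr:ext}(iii). The bending in (\ref{eq:surf}) is the
restriction of a map of the solid cylinder of radius two whose differential is
$I+O(\e)$, and such a map of a convex set is bi-Lipschitz.

Next we show that $S_v\cap S_{v'}=\emptyset$ for $v\ne v'$. Let $p\in C_v$ and
$p'\in C_{v'}$ have axial coordinates $t$ and $t'$. Suppose first that they do
not both lie in the patches $\{|x|<\delta/2\}$ of a common edge. At $Y=0$ the
two cylinders meet at most at a point of contact, and their axes are not
parallel. So there is a constant $c>0$ such that, for all small $Y$,
\[
|p-p'|\ge c\,(1+|t|+|t'|).
\]
The parametrization (\ref{eq:surf}) moves $p$ by at most $C\lambda\e(1+|t|)$,
and similarly for $p'$. Their images are therefore distinct.

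It remains to consider the region $\rho\le r\le\delta$ of an edge
$e=\{v,v'\}$. There the two surfaces are graphs, and their vertical separation
is
\[
z_{ve}+z_{v'e}=h_e+q_{ve}+q_{v'e}+(a_{ve}+a_{v'e})\log r+O(\e).
\]
At $r=\rho$ this agrees with the separation of the two boundary curves of
$N_e$, which is
\[
2\e c_e\log\frac{2\rho}{\e c_e}+O(\sigma)=\tfrac12c_e\lambda\e+O(\e).
\]
The functions $q_{ve}$ and $q_{v'e}$ are nonnegative, and they are
$O(\lambda^2\rho^2)=O(\e)$ at $r=\rho$. The logarithmic term increases with
$r$. Hence
\[
z_{ve}+z_{v'e}\ge\tfrac12c_e\lambda\e-C\e>0\qquad(\rho\le r\le\delta).
\]

Finally, $N_e$ lies within distance $C\lambda\rho$ of $o_e$, over the disc
$\{r\le\rho\}$. The only other points of $M_\e$ this close to $o_e$ lie on the
two graphs over $\{r\ge\rho\}$. So $N_e$ meets the other pieces only along its
boundary. We have shown that $M_\e$ is properly embedded, and in particular
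complete.

The surface $M_\e$ is connected because the graph is, and it is oriented by
its mean curvature vector. It has $2|V|$ ends and Euler characteristic
$-2|E|$, so its genus is $|E|-|V|+1$. By construction each end is a normal
graph over half of a round cylinder, of a function which is $O(\exp(-|t|))$ in
$C^{2,\al}$. Thus $K=O(\exp(-|t|))$ on the ends, and $\int|K|\,dA<\infty$. The
convergence as $\e\to0$ follows from Proposition~\ref{pr:ext}(iii). This
proves Theorem~\ref{th:glue}, and with it Theorem~\ref{th:main}.

\begin{remark}
A vertex of degree one has $F_v\ne0$, so the graph of a balanced configuration
is never a tree. Our argument does not decide whether there are examples of
genus zero, with an odd number of ends, or with four ends.
\end{remark}

\begin{thebibliography}{99}

\bibitem{D} C. Delaunay, {\it Sur la surface de r\'evolution dont la courbure
moyenne est constante}, J. Math. Pures Appl. 6 (1841), 309--320.

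\bibitem{GB} K. Gro\ss e-Brauckmann, {\it New surfaces of constant mean
curvature}, Math. Z. 214 (1993), 527--565.

\bibitem{GKS1} K. Gro\ss e-Brauckmann, R. Kusner and J. Sullivan,
{\it Constant mean curvature surfaces with cylindrical ends}, in Mathematical
Visualization (H.-C. Hege and K. Polthier, eds.), Springer, 1998, 107--116.

\bibitem{GKS2} K. Gro\ss e-Brauckmann, R. Kusner and J. Sullivan,
{\it Triunduloids: embedded constant mean curvature surfaces with three ends
and genus zero}, J. Reine Angew. Math. 564 (2003), 35--61.

\bibitem{GKS3} K. Gro\ss e-Brauckmann, R. Kusner and J. Sullivan,
{\it Coplanar constant mean curvature surfaces}, Comm. Anal. Geom. 15 (2007),
985--1023.

\bibitem{Hu} A. Huber, {\it On subharmonic functions and differential geometry
in the large}, Comment. Math. Helv. 32 (1957), 13--72.

\bibitem{K} N. Kapouleas, {\it Complete constant mean curvature surfaces in
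Euclidean three-space}, Ann. of Math. 131 (1990), 239--330.

\bibitem{KKS} N. Korevaar, R. Kusner and B. Solomon, {\it The structure of
complete embedded surfaces with constant mean curvature}, J. Differential
Geom. 30 (1989), 465--503.

\bibitem{KMP} R. Kusner, R. Mazzeo and D. Pollack, {\it The moduli space of
complete embedded constant mean curvature surfaces}, Geom. Funct. Anal. 6
(1996), 120--137.

\bibitem{MP} R. Mazzeo and F. Pacard, {\it Constant mean curvature surfaces
with Delaunay ends}, Comm. Anal. Geom. 9 (2001), 169--237.

\bibitem{MPP} R. Mazzeo, F. Pacard and D. Pollack, {\it Connected sums of
constant mean curvature surfaces in Euclidean 3 space}, J. Reine Angew. Math.
536 (2001), 115--165.

\bibitem{Me} W. H. Meeks III, {\it The topology and geometry of embedded
surfaces of constant mean curvature}, J. Differential Geom. 27 (1988),
539--552.

\bibitem{SW} I. Sterling and H. Wente, {\it Existence and classification of
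constant mean curvature multibubbletons of finite and infinite type}, Indiana
Univ. Math. J. 42 (1993), 1239--1266.

\bibitem{T} M. Traizet, {\it An embedded minimal surface with no symmetries},
J. Differential Geom. 60 (2002), 103--153.

\end{thebibliography}

\end{document}
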